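\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tdeg}{tdeg}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ol}{\overline}

\begin{document}
\title{Difference Equations over Finite Fields and Roots of Frobenius}
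\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the solutions of difference equations in a finite field $F$ with an arbitrary automorphism $x\mapsto x^q$. No relation between $q$ and $|F|$ is required. For a transformally regular difference variety of dimension $d$, we obtain the Lang--Weil estimate $|F|^d+O(|F|^{d-1/2+o(1)})$ on a dense open set, excluding only the twisted periodic fields. It follows that coarse dimension equals transformal dimension on quantifier free types in every aperiodic ultraproduct of finite difference fields.

The method applies to several automorphisms at once. Over $\F_{p^n}$ with $n$ prime, it gives square root cancellation in the additive character sum of any polynomial of nonconstant trace having boundedly many monomials of bounded $p$-adic digit sum, whatever its degree.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

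\subsection{Motivation and Background}
A difference equation becomes an algebraic equation when the symbol $\sigma$ is read as a Frobenius map $x\mapsto x^q$. Hrushovski \cite{Hr} proved that, for large $q$, this specialization is faithful over algebraically closed fields; see also \cite{SV}. Dor and Hrushovski \cite{DH} extended the transfer principle to algebraically closed valued fields.

One would like a transfer principle at the closed points of difference algebra, namely the finite fields with an automorphism. For fields without an automorphism this is provided by the Lang--Weil estimate \cite{LW}, which underlies the work of Ax \cite{Ax}. Using \cite{DH}, Hils, Hrushovski, Ye and Zou \cite{HHYZ} proved a first analogue. Let $X$ be a difference variety of transformal dimension $d>0$, and let $F$ be a finite field with $\sigma x=x^q$ and $q$ large. If $X$ has an $F$-point outside a certain subvariety of smaller dimension, then
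\[
|F|^d-q^c|F|^{d-1/2}\le |X(F)|\le q^c|F|^d ,
\]
where $c$ depends on $X$.

As those authors point out, this is meaningful only when $|F|$ is much larger than $q$. For most automorphisms of $\F_{p^n}$, the equations of $X$ have degree a sizeable power of $|F|$, and the estimates of Weil and Lang--Weil say nothing. The same obstacle is familiar in the study of character sums and cyclic codes, where it appears as the requirement that the degree be less than $|F|^{1/2}$. We remove this restriction for difference equations.

\subsection{Main Results}
Let $F=\F_Q$ with $Q=p^n$, and let $\phi x=x^p$. Fix integers $N,k\ge1$ and $\delta\ge2$, and automorphisms $\sigma_1,\ldots,\sigma_k$ of $F$. We consider expressions $f(\sigma_1x,\ldots,\sigma_kx)$, where $x\in F^N$ and $f$ is a polynomial over $F$ in $kN$ variables, of degree at most $\delta$. Put
\begin{equation}\label{eq:B}
B=3\,Q^{c\,n^{-1/k}},\qquad c=12(N+1)\log_2(30\delta).
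\end{equation}
Thus $B=Q^{o(1)}$ as $n\to\infty$, uniformly in $p$ and in the automorphisms.

\begin{thm}\label{thm:LW}
Assume that $n$ is prime. Let $X(F)\subseteq F^N$ be the solution set of any system of equations $f(\sigma_1x,\ldots,\sigma_kx)=0$ as above. If $X(F)$ is nonempty, there are integers $0\le d\le N$ and $1\le\nu\le B$ with
\[
\bigl||X(F)|-\nu Q^d\bigr|\le B\,Q^{d-1/2}.
\]
The value $d=N$ occurs only if $X(F)=F^N$.
\end{thm}

\begin{thm}\label{thm:Weil}
Assume that $n$ is prime. Let $h(x)=\Tr_{F/\F_p}f(\sigma_1x,\ldots,\sigma_kx)$ and let $\psi$ be a nontrivial additive character of $\F_p$. Then either $h$ is constant on $F^N$, or
\[
\Bigl|\sum_{x\in F^N}\psi(h(x))\Bigr|\le B\,Q^{N-1/2}.
\]
\end{thm}

A monomial whose exponent has digit sum $w$ in base $p$ is a product of $w$ conjugates of $x$. The case $N=1$ therefore gives:

\begin{cor}\label{cor:sparse}
Fix $s,w\ge1$ and let $n\to\infty$ through primes. Let $f\in\F_{p^n}[x]$ have at most $s$ monomials, each with exponent of digit sum at most $w$ in base $p$. Then, uniformly in $p$ and $f$:
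\begin{enumerate}
\item Either $f$ vanishes on $\F_{p^n}$, or it has at most $p^{o(n)}$ roots there.
\item Either $\Tr f$ is constant on $\F_{p^n}$, or $|\sum_x\psi(\Tr f(x))|\le p^{n/2+o(n)}$.
\end{enumerate}
\end{cor}

For composite $n$, subfields must be taken into account. With a single automorphism, the only fields we exclude are the following.

\begin{defn}
A finite difference field $(F,\sigma)$ is \emph{$C$-periodic} if $\sigma^a=\phi^b$ for some integers $a,b$ with $1\le a\le C$ and $p^{|b|}\le C$. An ultraproduct of finite difference fields is \emph{aperiodic} if, for every $C$, almost no factor is $C$-periodic.
\end{defn}

In characteristic zero, aperiodicity says that $\sigma$ has infinite order. In characteristic $p$, it says that no positive power of $\sigma$ is a power of $\phi$.

\begin{thm}\label{thm:composite}
For every $\eta>0$ there is $C=C(\eta,N,k,\delta)$ such that Theorems \ref{thm:LW} and \ref{thm:Weil} hold with $B=Q^\eta$, for arbitrary $n\ge2$, under either of the following hypotheses:
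\begin{enumerate}
\item No automorphism $\phi^{m_0}\sigma_1^{m_1}\cdots\sigma_k^{m_k}$ with all $|m_j|\le C$ has order in $[2,C]$. This holds if all prime factors of $n$ exceed $C$.
\item We have $\sigma_j=\sigma^{j-1}$ for all $j$, and $(F,\sigma)$ is not $C$-periodic.
\end{enumerate}
\end{thm}

For a single automorphism we also identify the main term. In difference algebra, the role of absolute irreducibility is played by the following condition.

\begin{defn}\label{def:regular}
Let $X$ be an irreducible difference variety over $K$, with function field $L$. We call $X$ \emph{transformally regular} if:
\begin{enumerate}
\item Every element of $L$ which is transformally algebraic over $K$ lies in $K$.
\item No proper finite extension of $L\ol K$ is Galois over $L$ and $\sigma$-invariant.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $F=\prod F_i/\mathcal U$ be an aperiodic ultraproduct of finite difference fields. Let $X$ be a transformally regular difference variety over $F$, of transformal dimension $d$. Then for every sufficiently small nonempty open $U\subseteq X$ and every $\eta>0$, we have
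\[
\bigl||U(F_i)|-|F_i|^d\bigr|\le|F_i|^{d-1/2+\eta}\qquad\text{for almost all }i.
\]
\end{thm}

In particular $X(F)$ is dense in $X$, so $F$ has a transformal analogue of the PAC property. Proposition \ref{prop:mixing-count} gives a version without ultraproducts.

The \emph{coarse dimension} of a formula $\varphi$ over $F$ is $\lim_{\mathcal U}\log|\varphi(F_i)|/\log|F_i|$. That of a partial type is the infimum over its formulas.

\begin{thm}\label{thm:coarse}
Let $F$ be an aperiodic ultraproduct of finite difference fields, $A\subseteq F$ a difference subfield, and $\xi$ a finite tuple in $F$. Then the coarse dimension of the quantifier free type of $\xi$ over $A$ equals the transformal transcendence degree of $\xi$ over $A$.
\end{thm}

This was conjectured by Zou \cite{Zou} and proved in \cite[Theorem C]{HHYZ} for ultraproducts in which $q\to\infty$ and $\log|F|/\log q\to\infty$. Aperiodicity is necessary, since otherwise every element is transformally algebraic.

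We make some comments on these results.

\textbf{Optimality.} The exponent $1/2$ in Corollary \ref{cor:sparse} is optimal, as one sees by adding a variable linear term to $f$ and applying Parseval's identity. The Hermitian curve shows that the exponent in the error term of the Lang--Weil estimate is optimal and that $\eta$ cannot be removed; see Example \ref{ex:hermitian}. Some hypothesis is needed in Theorem \ref{thm:composite}. Indeed, if $Q=q^3$ and $f$ is a suitable multiple of the norm $x^{1+q+q^2}$, then the character sum equals $-q^2-q$.

Neither condition of Definition \ref{def:regular} can be dropped from Theorem \ref{thm:main}. The variety $\sigma y=y$ in the plane has $|F|\cdot|\Fix(\sigma)|$ points. The variety $y^2=x\sigma x$, considered in \cite{HHYZ}, has $2|F|-1$ points in odd characteristic.

\textbf{Limitations.} For several automorphisms we do not determine $d$ and $\nu$ from the equations. We also say nothing about formulas with quantifiers.

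\textbf{Previous Work.} Besides \cite{HHYZ}, the closest work is that of Kaufman and Lovett \cite{KL}. For the polynomials of Corollary \ref{cor:sparse} they prove a bound $Q^{1-\epsilon}$, with $\epsilon$ small and depending on $s$ and $w$. Their result holds for all $n$ and allows an additional summand of degree below $Q^{1/2}$, which ours does not. Sum-product methods give small power savings for other sparse sums \cite{BC}.

Endomorphisms of which a power is a Frobenius map occur in the theory of the Suzuki and Ree groups \cite[\S11]{DL}. Finite fields satisfying a fixed identity $\sigma^a=\phi^b$ were studied by Ryten \cite{Ry}. Dobbertin's multivariate method \cite{Do} exploits such identities for particular exponents. Our starting point is that every automorphism satisfies such an identity with $a$ and $b$ small compared with $n$. Dirichlet's principle is applied to the exponents of a sparse polynomial in \cite{CFK}; we apply it to the positions of their digits. Cyclic shifts of coordinates, combined with Galois conjugation of eigenvalues, appear in Wan's work on partial zeta functions \cite{Wan}.

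\subsection{Roots of Frobenius}
The following example shows how the proof works.

\begin{example}
Let $F=\F_{2^{101}}$ and $\sigma=\phi^{64}$. The monomial $x\cdot\sigma x\cdot\sigma^2x$ is the function $x^{1+2^{27}+2^{64}}$, and all its conjugates have degree larger than $|F|^{1/2}$. Let $\theta=\phi^{38}$. Then $\theta^8=\phi$ and $\theta^7=\sigma$. In terms of $x_i=\theta^ix$, the monomial is $x_0x_7x_{14}=x_0x_7x_6^2$.

Now regard $x_0,\ldots,x_7$ as independent coordinates on $\A^8$, with the rule $x_{i+8}=x_i^2$. Let $g$ be the endomorphism $x_i\mapsto x_{i+101}$. The fixed points of $g$ are identified with $F$, and $g^8$ is the Frobenius endomorphism of $\A^8$ over $F$. The character sum of our monomial is governed by the action of $g$ on the double cover
\[
y^2-y=\sum_{i=0}^{7}x_ix_{i+7}x_{i+14},
\]
whose right hand side has degree $7$.
\end{example}

In general we find $\theta$ with $\theta^a=\phi$ such that $a$ is small and all the $\sigma_j$ are small powers of $\theta$. The solutions are then the fixed points of an $a$-th root of Frobenius on a variety whose Betti numbers are $Q^{o(1)}$.

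At first sight this gains too little. An eigenvalue of $g$ in weight $w$ has size $Q^{w/2a}$, so consecutive weights differ only by a factor $Q^{1/2a}$. The key point is Lemma \ref{lem:weights}: \emph{the weights not divisible by $a$ contribute exactly zero}. The gap is therefore $Q^{1/2}$, as in the classical estimate.

\subsection{A Word on Prerequisites}
We use three results on $\ell$-adic cohomology, stated as Facts \ref{fact:deligne}, \ref{fact:fujiwara} and \ref{fact:betti}. For basic difference algebra see \cite{Co} or \cite[Section 3]{DH}. Neither valuation theory nor the twisted Lang--Weil estimate is used in the proofs.

\subsection{Organization of the Paper}
In Section \ref{sec:roots} we count fixed points of a root of Frobenius. In Section \ref{sec:several} we attach such a root to a system of equations and prove Theorems \ref{thm:LW}, \ref{thm:Weil} and \ref{thm:composite}. In Section \ref{sec:mixing} we compute the main term for mixing correspondences. In Section \ref{sec:algebra} we construct such correspondences from difference field extensions. Section \ref{sec:ultra} contains the proofs of Theorems \ref{thm:main} and \ref{thm:coarse}.

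\subsection{Conventions and Notation}
Difference fields are perfect and inversive. We write $K(\xi)_\sigma$ for the difference field generated by $\xi$ over $K$; function fields of difference varieties are understood in this sense. An algebraic closure of $E$ is denoted by $\ol E$. A normal extension of a difference field is \emph{$\sigma$-invariant} if it is stable under one, or equivalently every, extension of $\sigma$ to the algebraic closure.

Algebraic varieties are reduced and quasi-affine. Their dimensions, components and fibers are taken over an algebraic closure. We write $V^\sigma$ for the variety obtained by applying $\sigma$ to the coefficients of $V$. Logarithms are to base $2$, and ultraproducts are taken over a countable index set.

\section{Roots of Frobenius}\label{sec:roots}

In this section we prove a Lang--Weil estimate for endomorphisms of which a power is the Frobenius. Fix $Q=p^n$, an integer $a\ge1$ \emph{coprime to $n$}, and a variety $Z$ over $\F_Q$ with Frobenius endomorphism $\Fr$. Fix a prime $\ell\ne p$ and an isomorphism $\ol{\Q}_\ell\cong\mathbf C$. Write $H^i_c$ for the compactly supported $\ell$-adic cohomology of $Z$ over $\ol\F_Q$, and put $B(Z)=\sum_i\dim H^i_c$.

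\begin{defn}
An \emph{$a$-th root of Frobenius} on $Z$ is a finite endomorphism $g$ of $Z$ over $\F_Q$ with $g^a=\Fr$.
\end{defn}

Such a $g$ is a homeomorphism of $Z(\ol\F_Q)$. The set $\Fix(g^e)$ lies in $Z(\F_{Q^e})$, so it is finite.

\begin{fact}[Deligne {\cite[\S3.3]{De}}]\label{fact:deligne}
Every eigenvalue $\beta$ of $\Fr$ on $H^i_c$ is an algebraic integer. There is an integer $w\le i$, the \emph{weight} of $\beta$, such that all complex conjugates of $\beta$ have absolute value $Q^{w/2}$.
\end{fact}

\begin{fact}[Fujiwara \cite{Fu}; see also \cite{Va}]\label{fact:fujiwara}
Let $h$ be a finite endomorphism of $Z$ over $\F_Q$. Then for all sufficiently large $j$,
\[
|\Fix(h\circ\Fr^j)|=\sum_i(-1)^i\Tr\bigl(h\circ\Fr^j\mid H^i_c\bigr).
\]
\end{fact}

\subsection{The Trace Formula}
Let $g$ be an $a$-th root of Frobenius. For $\gamma\in\mathbf C$, let $m_\gamma$ be the alternating sum of the multiplicities of $\gamma$ as an eigenvalue of $g$ on the $H^i_c$. Then $\sum|m_\gamma|\le B(Z)$. If $m_\gamma\neq0$, then $\gamma^a$ is an eigenvalue of $\Fr$, so $\gamma$ is a nonzero algebraic integer.

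\begin{lem}\label{lem:trace}
The function $\gamma\mapsto m_\gamma$ is invariant under $\Gal(\ol\Q/\Q)$. The equality
\[
|\Fix(g^e)|=\sum_\gamma m_\gamma\gamma^e
\]
holds for $e=1$ and for all sufficiently large $e$.
\end{lem}

\begin{proof}
Write $u_e$ and $v_e$ for the two sides. Applying Fact \ref{fact:fujiwara} to $g,\ldots,g^a$ gives $u_e=v_e$ for large $e$. So $v_e$ is an integer for large $e$. The sequences $(\gamma^e)_{e\ge e_0}$ are linearly independent for any $e_0$, and the Galois invariance follows. In particular $v_1\in\Z$.

Let $r$ be a large prime. The orbits of $g$ on $\Fix(g^r)$ have size $1$ or $r$, so $u_r\equiv u_1\pmod r$. Since the $\gamma$ are algebraic integers, $v_r\equiv v_1^r\equiv v_1\pmod r$. Thus $u_1\equiv v_1$ modulo every large prime, and $u_1=v_1$.
\end{proof}

\subsection{Cancellation of Fractional Weights}
For an eigenvalue $\beta$ of $\Fr$, put
\[
t_\beta=\sum_{\gamma^a=\beta}m_\gamma\gamma .
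\]
The eigenvalues $\gamma$ with $\gamma^a=\beta$ contribute $t_\beta\beta^j$ to the trace of $g^{1+aj}$.

\begin{lem}\label{lem:weights}
If $t_\beta\ne0$, then the weight $w$ of $\beta$ is divisible by $a$.
\end{lem}

\begin{proof}
Let $E$ be the set of algebraic numbers $z$ with $\iota(\bar z)=\ol{\iota(z)}$ for all $\iota\in\Gal(\ol\Q/\Q)$, where the bar on a number denotes complex conjugation. Then $E$ is a field. It contains the roots of unity. It also contains $\beta$, since $\ol{\iota(\beta)}=Q^w/\iota(\beta)$ for every $\iota$.

By Lemma \ref{lem:trace}, every automorphism fixing $\beta$ fixes $t_\beta$. Hence $t_\beta\in\Q(\beta)\subseteq E$. Choose $\gamma$ with $\gamma^a=\beta$. Then $t_\beta/\gamma$ is a nonzero integer combination of roots of unity, so $\gamma\in E$. Consequently
\[
\iota(\gamma\bar\gamma)=|\iota(\gamma)|^2=Q^{w/a}
\]
for every $\iota$. This shows that $Q^{w/a}=p^{nw/a}$ is rational. Since $a$ is coprime to $n$, it divides $w$.
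\end{proof}

\subsection{The Estimate}

\begin{prop}\label{prop:irreducible}
Assume that $Z$ has exactly one irreducible component of maximal dimension. Then $\dim Z=ad$ for an integer $d$, and
\[
\bigl||\Fix(g^e)|-Q^{ed}\bigr|\le B(Z)\,Q^{e(d-1/2)}
\]
for $e=1$ and for all sufficiently large $e\equiv1\pmod a$.
\end{prop}

\begin{proof}
Let $D=\dim Z$. The top cohomology $H^{2D}_c$ is a line, on which $g$ acts by its degree on the top component. This degree is a positive integer whose $a$-th power is $Q^D$. So $a$ divides $nD$, hence $D=ad$, and the degree is $Q^d$.

All the other eigenvalues of $\Fr$ have weight less than $2ad$. By Lemma \ref{lem:weights}, those which contribute to the trace of $g^e$ have weight at most $a(2d-1)$. The corresponding $\gamma$ satisfy $|\gamma|\le Q^{d-1/2}$, and Lemma \ref{lem:trace} gives the result.
\end{proof}

In general the top components may be permuted by $g$, and the fixed points then lie in their intersections. It is not necessary to bound the Betti numbers of these intersections.

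\begin{prop}\label{prop:general}
If $\Fix(g)$ is nonempty, there are integers $d\ge0$ and $1\le\nu\le B(Z)$ with $ad\le\dim Z$ and
\[
\bigl||\Fix(g)|-\nu Q^d\bigr|\le B(Z)\,Q^{d-1/2}.
\]
\end{prop}

\begin{proof}
Consider the smallest family of irreducible closed sets which contains the components of $Z$ and the components of the intersection of any two of its members. It is finite, and every point lies in a unique smallest member. This partitions $Z$ into irreducible locally closed strata, which are permuted by $g$. Let $M$ be a common multiple of $a$ and the order of this permutation.

For $e\equiv1\pmod M$, the fixed points of $g^e$ lie in the $g$-stable strata. There is at least one such stratum. Each of them is defined over $\F_Q$, and $g$ restricts to a root of Frobenius on it. By Proposition \ref{prop:irreducible} their dimensions are multiples of $a$. Let $ad$ be the largest one, attained by $\nu\ge1$ strata. The same Proposition gives
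\[
|\Fix(g^e)|=\nu Q^{ed}+O\bigl(Q^{e(d-1/2)}\bigr)\qquad(e=1+Mj,\ j\to\infty),
\]
with an implied constant over which we have no control.

On the other hand, for $j=0$ and for large $j$, Lemma \ref{lem:trace} gives
\[
|\Fix(g^{1+Mj})|=\sum_\alpha c_\alpha\alpha^j,\qquad c_\alpha=\sum_{\gamma^M=\alpha}m_\gamma\gamma .
\]
If an exponential sum in $j$ is $O(R^j)$, then its terms with $|\alpha|>R$ vanish; this is seen from the poles of its generating function. Hence $c_\alpha=0$ whenever $|\alpha|>Q^{M(d-1/2)}$, except for $\alpha=Q^{Md}$, where $c_\alpha=\nu Q^d$. The last equality implies $\nu\le B(Z)$. Taking $j=0$, we find that $|\Fix(g)|-\nu Q^d$ is the sum of the $m_\gamma\gamma$ with $|\gamma|\le Q^{d-1/2}$.
\end{proof}

\section{Equations in Several Automorphisms}\label{sec:several}

We now realize the solutions of a difference equation as the fixed points of a root of Frobenius. Throughout, $F=\F_Q$ with $Q=p^n$.

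\subsection{The Variety Attached to a System}\label{ss:variety}

\begin{defn}
A \emph{common root} for $\sigma_1,\ldots,\sigma_k\in\Aut F$ is an automorphism $\theta$ of $F$, together with integers $a,M\ge1$ and $b_1,\ldots,b_k\in[-M,M]$, such that
\[
\theta^a=\phi,\qquad\theta^{b_j}=\sigma_j .
\]
Its \emph{size} is $\kappa=(a+M\log p)/\log Q$.
\end{defn}

Since $\phi$ generates $\Aut F$, so does $\theta$, and $a$ is coprime to $n$.

Fix a common root and a system of equations $f(\sigma_1x,\ldots,\sigma_kx)=0$ in $x\in F^N$, with solution set $X(F)$. Let $\X$ be the set of sequences $(x_i)_{i\in\Z}$ in $\ol F^N$ such that, for all $i$ and all $f$ in the system,
\begin{equation}\label{eq:X}
x_{i+a}=\phi(x_i),\qquad f^{\theta^i}(x_{i+b_1},\ldots,x_{i+b_k})=0 .
\end{equation}
Given the first condition, the second one for $i+a$ is the $p$-th power of the second one for $i$. So it suffices to impose it for $0\le i<a$. Using the coordinates $x_{-M},\ldots,x_{a-M-1}$, we regard $\X$ as a closed subvariety of $\A^{Na}$ over $F$. Since $\theta^n=1$, the shift
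\[
g\colon(x_i)\mapsto(x_{i+n})
\]
is an endomorphism of $\X$. It is an $a$-th root of Frobenius, because $x_{i+an}=\phi^n(x_i)$.

\begin{lem}\label{lem:fixed}
The map $x\mapsto(\theta^ix)_i$ is a bijection from $X(F)$ onto $\Fix(g)$.
\end{lem}

\begin{proof}
This map is injective and takes values in $\Fix(g)$. Conversely, let $(x_i)$ be a fixed point. It is fixed by $\Fr$, so its entries lie in $F^N$. Choose $a'$ with $aa'\equiv1\pmod n$. Then $x_{i+1}=x_{i+aa'}=\phi^{a'}x_i=\theta x_i$, and $x_0\in X(F)$.
\end{proof}

\begin{fact}[Wan--Zhang {\cite[\S1.1]{WZ}}, refining \cite{Ka}]\label{fact:betti}
If $Z\subseteq\A^m$ is defined by any number of equations of degree at most $\delta$, then $B(Z)\le3(24\delta+12)^m$.
\end{fact}

\begin{lem}\label{lem:betti}
If the equations have degree at most $\delta$, where $\delta\ge2$, then $B(\X)\le3\,Q^{6N\kappa\log(30\delta)}$.
\end{lem}

\begin{proof}
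Use all the coordinates $x_{-M},\ldots,x_{a+M-1}$. Then $\X$ is defined by equations of degree at most $\delta$, together with $2MN$ equations of the form $z'=z^p$. By repeated squaring, each of the latter can be replaced by quadratic equations at the cost of at most $2\log p$ new coordinates. This does not change $\X$ up to isomorphism. The number of coordinates is now at most
\[
N(a+2M)+4MN\log p\le6N\kappa\log Q .
\]
Apply Fact \ref{fact:betti}, noting that $24\delta+12\le30\delta$.
\end{proof}

\subsection{Existence of Small Roots}
Write $\sigma_j=\phi^{r_j}$. Suppose that $a\geq1$ is coprime to $n$ and that $b_j\equiv ar_j\pmod n$. Then $\theta=\phi^{a'}$, with $aa'\equiv1\pmod n$, satisfies $\theta^a=\phi$ and $\theta^{b_j}=\sigma_j$. Finding small roots is thus a lattice problem.

\begin{lem}\label{lem:prime}
If $n$ is prime and $\sigma_1=1$, there is a common root of size at most $2n^{-1/k}$.
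\end{lem}

\begin{proof}
The vectors $(a,b_2,\ldots,b_k)$ with $b_j\equiv ar_j\pmod n$ form a lattice of covolume $n^{k-1}$. By Minkowski's theorem, it has a nonzero vector with entries at most $n^{1-1/k}<n$ in absolute value. Necessarily $a\ne0$, so $a$ is coprime to $n$. After a change of sign we have $a>0$. Take $b_1=0$ and $M=\lfloor n^{1-1/k}\rfloor$.
\end{proof}

\begin{lem}\label{lem:torsion}
For every $\epsilon>0$ there is $C=C(\epsilon,k)$ such that hypothesis (1) of Theorem \ref{thm:composite}, with $n\geq2$, gives a common root of size at most $2\epsilon$.
\end{lem}

\begin{proof}
We may assume that $\epsilon<1/2$. Put $r_0=1$ and $r=(r_0,\ldots,r_k)$, and consider
\[
P(t)=\prod_{j=0}^k\cos^{2D}(\pi t_j)=\sum_{m\in[-D,D]^{k+1}}c_m\exp(2\pi i\,m\cdot t).
\]
The $c_m$ are nonnegative with sum $1$, and $c_0\ge(2D+1)^{-k-1}$. Choose $D$ with $\cos^{2D}(\pi\epsilon)<c_0/2$. Then choose $C\ge D$ such that Euler's function satisfies $1/\varphi(e)<c_0/2$ for all $e>C$.

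Let $e_m$ be the order of $m\cdot r$ in $\Z/n$. By hypothesis, $e_m=1$ or $e_m>C$. By the formula for Ramanujan sums, the average of $P(ur/n)$ over the units $u$ of $\Z/n$ is
\[
\sum_mc_m\frac{\mu(e_m)}{\varphi(e_m)}\ge\frac{c_0}2 .
\]
So for some unit $u$, each $ur_j/n$ is within $\epsilon$ of an integer. Replacing $u$ by $-u$ if necessary, let $a>0$ and $b_j$ be the residues of $u$ and $ur_j$ of least absolute value. All of them are at most $\epsilon n$ in absolute value. Take $M=\lfloor\epsilon n\rfloor$.
\end{proof}

\begin{lem}\label{lem:aperiodic}
For every $\epsilon>0$ and $a_0\ge2$ there is $C$ with the following property. If $(F,\sigma)$ is not $C$-periodic, then there are $\theta\in\Aut F$ and coprime integers $a\ge a_0$ and $b$ with
\[
\theta^a=\phi,\qquad\theta^b=\sigma,\qquad\max(a,|b|\log p)\le\epsilon\log Q .
\]
\end{lem}

\begin{proof}
Since $\sigma^n=1$, we have $n>C$. Write $\sigma=\phi^r$ and let $\Lambda$ be the lattice of pairs $(a,b)$ with $b\equiv ar\pmod n$, that is, with $\sigma^a=\phi^b$. Use the norm $\|(a,b)\|=\max(|a|,|b|\log p)$. By Minkowski's second theorem, $\Lambda$ has a basis $\lambda_1,\lambda_2$ with
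\[
\|\lambda_1\|\le\|\lambda_2\|,\qquad\|\lambda_1\|\,\|\lambda_2\|\le\log Q .
\]
In particular $\|\lambda_1\|\le\sqrt{\log Q}$. The nonzero vectors with $a=0$ have norm at least $\log Q$, so $\lambda_1$ has nonzero first coordinate. As $(F,\sigma)$ is not $C$-periodic, $\|\lambda_1\|>\log C$. Therefore $\|\lambda_2\|\le\log Q/\log C$.

We look for $(a,b)$ among the vectors $\lambda_2+j\lambda_1$. Each is part of a basis of $\Lambda$, so a common divisor of its coordinates divides $n$. Since $(1,r)\in\Lambda$, a given prime divides both coordinates for at most one residue class of $j$ modulo that prime. Let $\omega$ be the number of primes dividing $n$, and put $J=4^\omega+1$. By inclusion and exclusion, any $J$ consecutive values of $j$ include at least $J2^{-\omega}-2^\omega>0$ for which the coordinates are coprime. Fewer than $2a_0$ values of $j$ give $|a|<a_0$. So some $0\le j<2a_0J$ gives coprime coordinates with $|a|\ge a_0$, and then
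\[
\|(a,b)\|\le\frac{\log Q}{\log C}+2a_0J\sqrt{\log Q}.
\]
We have $J=n^{o(1)}$ and $C<n\le\log Q$. The right hand side is therefore at most $\epsilon\log Q$ when $C$ is large. Change the sign so that $a>0$. Finally $a$ is coprime to $n$, since a common prime factor would divide $b$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:LW}, \ref{thm:Weil} and \ref{thm:composite}}
If $n$ is prime, substitute $\sigma_1^{-1}x$ for $x$ to arrange that $\sigma_1=1$, and take the common root of Lemma \ref{lem:prime}. By Lemma \ref{lem:betti}, a system in at most $N+1$ unknowns then has $B(\X)\le B$, with $B$ as in \eqref{eq:B}.

In the two cases of Theorem \ref{thm:composite}, use Lemma \ref{lem:torsion}, or Lemma \ref{lem:aperiodic} with $M=k|b|$. The size of the root can be made arbitrarily small, and $n>C$. So $B(\X)\le B=Q^\eta$ if $C$ is large. The rest of the argument is the same in all cases.

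\textbf{The number of solutions.} Apply Lemma \ref{lem:fixed} and Proposition \ref{prop:general}. We have $ad\le\dim\X\le aN$. If $d=N$, then $\X=\A^{Na}$, so $X(F)=F^N$.

\textbf{The character sum.} For $c\in F$ consider the equation
\[
\theta y-y=f(\sigma_1x,\ldots,\sigma_kx)-c
\]
in $(x,y)\in F^{N+1}$. It involves only powers $\theta^j$ with $|j|\le M$, so the construction of \ref{ss:variety} gives a variety $\X_c$ with $B(\X_c)\le B$. Since $\theta$ generates $\Aut F$, the map $\theta-1$ has kernel $\F_p$, and its image is the kernel of the trace. Thus the equation has $p\,|h^{-1}(\Tr c)|$ solutions.

Add up the equations \eqref{eq:X} for $0\le i<a$. This identifies $\X_c$, up to homeomorphism, with the Artin--Schreier cover of $\A^{Na}$ given by
\[
y_0^p-y_0=\sum_{i=0}^{a-1}\Bigl(f^{\theta^i}(x_{i+b_1},\ldots,x_{i+b_k})-\theta^ic\Bigr).
\]
The projection to $\A^{Na}$ commutes with $g$. The cover is either irreducible or a disjoint union of $p$ copies of $\A^{Na}$. Which case occurs does not depend on $c$.

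Suppose that the cover splits. Choose $c$ with $\Tr c=h(0)$, so that $g$ has a fixed point on $\X_c$. The sheet through this point is $g$-stable. Every fixed point of $g$ on $\A^{Na}$ therefore lifts to a fixed point on $\X_c$, which means that $h$ is constant.

Otherwise Proposition \ref{prop:irreducible} applies with $d=N$, and gives
\[
\bigl|\,|h^{-1}(t)|-Q^N/p\,\bigr|\le BQ^{N-1/2}/p\qquad(t\in\F_p).
\]
Multiply by $\psi(t)$ and sum over $t$. \qed

We record one more consequence for later use.

\begin{cor}\label{cor:zeros}
For all $N,s,\delta$ and $\eta>0$ there is $C$ with the following property. If $(F,\sigma)$ is not $C$-periodic, then a nonzero difference polynomial $f$ over $F$ in $N$ variables, of order at most $s$ and degree at most $\delta$, has at most $|F|^{N-1+\eta}$ zeros in $F^N$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:aperiodic} with $a_0>s$. The indices $0,b,\ldots,sb$ are distinct modulo $a$. Hence $f(x_0,x_b,\ldots,x_{sb})$ does not vanish identically on $\A^{Na}$, and $\dim\X<Na$. Proposition \ref{prop:general} now bounds the number of zeros by $2B(\X)Q^{N-1}$. Conclude by Lemma \ref{lem:betti}.
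\end{proof}

\section{Mixing Correspondences}\label{sec:mixing}

From now on there is a single automorphism $\sigma$. We give a geometric condition which forces $\X$ to have just one top component.

\subsection{Chains}
A \emph{correspondence} over a difference field $K$ is a pair $(V,W)$, where $V\subseteq\A^N$ is closed and irreducible and $W\subseteq V\times V^\sigma$ is closed, both being defined over $K$. For a difference field $K'\supseteq K$, put
\[
X_W(K')=\{x\in V(K'):(x,\sigma x)\in W\}.
\]
Let $W^{[k]}$ be the variety of \emph{chains} $(z_0,\ldots,z_k)$ with $(z_j,z_{j+1})\in W^{\sigma^j}$ for $0\le j<k$. We call $z_0\in V$ the \emph{source} of the chain and $z_k\in V^{\sigma^k}$ its \emph{target}.

\begin{defn}\label{def:mixing}
Let $v=\dim V$. The correspondence is \emph{$k$-mixing of dimension $d$} if there is a closed subset $D\subseteq W^{[k]}$ such that:
\begin{enumerate}
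\item The chains with a given source form a set of dimension at most $kd$. Those lying in $D$ form a set of dimension less than $kd$.
\item The map $W^{[k]}\setminus D\to V\times V^{\sigma^k}$ given by source and target is dominant. Its nonempty fibers are irreducible of dimension $kd-v$.
\end{enumerate}
It is \emph{mixing of dimension $d$} if this holds for two consecutive values $k,k+1$.
\end{defn}

Here the empty set has dimension $-\infty$.

\begin{lem}\label{lem:closed}
Let $(V,W)$ be a correspondence over a finite difference field $F$ which is $k$-mixing and $(k+1)$-mixing of dimension $d$. Suppose that $\sigma^a=\phi^b$ on $F$, where $a\ge k(k+v+2)$. Then
\[
Z=\{(z_0,\ldots,z_a)\in W^{[a]}:z_a=\phi^b(z_0)\}
\]
has dimension $ad$, and it has exactly one component of that dimension.
\end{lem}

\begin{proof}
Write $a=k_1+\cdots+k_m$ with $k_j\in\{k,k+1\}$ and $m\ge v+2$. Cut a chain into $m$ consecutive blocks of these lengths. The map $\phi^b\colon V\to V^{\sigma^a}$ is a homeomorphism, so we may regard the blocks as arranged in a circle. Extend $\sigma$ to $\ol F$. Each block lies in a conjugate of $W^{[k_j]}$, and we call it \emph{bad} if it lies in the corresponding conjugate of $D$. We stratify $Z$ according to which blocks are bad.

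Suppose that all blocks are bad. Choose the source of the first block, and then the blocks in order. The dimension is at most
\[
v+\sum_j(k_jd-1)<ad .
\]

Suppose that block $j$ is not bad but some other block is. Choose the target of block $j$, and then the other blocks in circular order. Both ends of block $j$ are now determined, and we choose it last. The dimension is at most
\[
v+\bigl((a-k_j)d-1\bigr)+(k_jd-v)<ad .
\]

Finally consider the open subset of $Z$ on which no block is bad. Map it to the product of $m$ conjugates of $V$, by taking the sources of the blocks. This product is irreducible of dimension $mv$. By condition (2), the map is dominant, and its nonempty fibers are irreducible of dimension $ad-mv$. So this open set has dimension $ad$. A component of that dimension dominates the base and contains the general fiber, so it is unique.
\end{proof}

\subsection{The Main Term}

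\begin{prop}\label{prop:mixing-count}
For all $N,k,\delta$ and $\eta>0$ there is $C$ with the following property. Let $(F,\sigma)$ be a finite difference field which is not $C$-periodic. Let $(V,W)$ be a correspondence over $F$ with $V\subseteq\A^N$ and with $W$ defined by equations of degree at most $\delta$. If it is $k$-mixing and $(k+1)$-mixing of dimension $d$, then
\[
\bigl||X_W(F)|-|F|^d\bigr|\le|F|^{d-1/2+\eta}.
\]
\end{prop}

\begin{proof}
Take $\theta,a,b$ as in Lemma \ref{lem:aperiodic}, with $a_0=k(k+N+2)$ and with $\epsilon$ small. The variety $\X$ consists of the sequences with $x_{i+a}=\phi(x_i)$ and $(x_i,x_{i+b})\in W^{\theta^i}$ for all $i$. By Lemma \ref{lem:betti}, we may assume that $B(\X)\le|F|^\eta$.

Put $z_j=x_{jb}$. Since $a$ and $b$ are coprime, the indices $0,b,\ldots,(a-1)b$ represent all the classes modulo $a$. So $z_0,\ldots,z_{a-1}$ are obtained from the coordinates of $\X$ by a permutation and by powers of $\phi$. Moreover $z_a=\phi^b(z_0)$, and the equations of $\X$ become $(z_j,z_{j+1})\in W^{\sigma^j}$ for $0\le j<a$. Thus $\X$ is homeomorphic to the variety $Z$ of Lemma \ref{lem:closed}. Now apply Proposition \ref{prop:irreducible} and Lemma \ref{lem:fixed}.
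\end{proof}

\begin{example}\label{ex:hermitian}
Consider the equation $\sigma y+y=x\sigma x$. It is presented by $V=\A^2$ and $W=\{y_1+y_0=x_0x_1\}$. Chains of length $2$ and $3$ satisfy, respectively,
\[
x_1(x_2-x_0)=y_2-y_0,\qquad(x_1-x_3)(x_0-x_2)=y_3+y_0-x_0x_3 .
\]
Take for $D$ the loci $x_2=x_0$ and $(x_1-x_3)(x_0-x_2)=0$. This shows that the correspondence is mixing of dimension $1$.

Over $F=\F_{q^{2m}}$ with $\sigma x=x^q$, we obtain the affine Hermitian curve, which has $q^{2m}-q(q-1)(-q)^m$ points. The error term has order $|F|^{1/2+1/m}$. The field is not $C$-periodic when $m$ and $q$ are large, so $\eta$ cannot be omitted from Proposition \ref{prop:mixing-count}.
\end{example}

\section{Difference Algebra}\label{sec:algebra}

We show that a difference field extension without transformally algebraic elements is presented by a mixing correspondence, after a finite cover.

Throughout this section, $K$ is a difference field and $L=K(\xi)_\sigma$ for a finite tuple $\xi$. \emph{We assume that every element of $L$ which is transformally algebraic over $K$ lies in $K$.} Let $d$ be the transformal transcendence degree of $L$ over $K$, and let $X$ be the irreducible difference variety with generic point $\xi$.

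\begin{prop}\label{prop:presentation}
There is a finite extension $\widetilde L$ of $L\ol K$, Galois over $L$ and $\sigma$-invariant, with the following property. Let $L'$ be a difference field algebraic over $L$, with $L'\cap\ol K=K$ and $\widetilde L\subseteq L'\ol K$. Let $\varphi$ be a quantifier free formula over $K$ satisfied by $\xi$. Then there are a mixing correspondence $(V,W)$ of dimension $d$ over $K$ and a coordinate projection $\pi$ such that, for every difference field $K'\supseteq K$:
\begin{enumerate}
\item The projection $\pi$ maps $X_W(K')$ into $\varphi(K')$, with fibers of bounded size.
\item If $L'=L$, then $\pi$ is a bijection from $X_W(K')$ onto $U(K')$, where $U$ is a nonempty open subset of $X$ independent of $K'$.
\end{enumerate}
\end{prop}

The proof occupies the rest of the section. Fix an extension of $\sigma$ to $\Omega=\ol L$. The field $\widetilde L$ will not depend on this choice, so when $L'$ is given we may assume that it is a difference subfield of $\Omega$. Independence means algebraic independence, over $\ol K$ unless otherwise stated.

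\subsection{Independence at a Distance}
The increments of the function $j\mapsto\tdeg_KK(\xi,\ldots,\sigma^j\xi)$ are nonincreasing, and they are eventually equal to $d$. A \emph{window} is a tuple $(\xi,\ldots,\sigma^J\xi)$, with $J$ so large that all the later increments equal $d$. A \emph{state} is a finite tuple in $\Omega$ which contains a window and is algebraic over it. Given a state $y$, write
\[
y_i=\sigma^iy,\qquad E_i=\ol K(y_i),\qquad E_{ij}=\ol K(y_i,\ldots,y_j),\qquad v=\tdeg_{\ol K}E_0 .
\]
Then $\tdeg_{\ol K}E_{ij}=v+(j-i)d$. Comparing transcendence degrees gives the Markov property:
\begin{equation}\label{eq:markov}
\ol{E_{ij}}\text{ and }\ol{E_{jl}}\text{ are linearly disjoint over }\ol{E_j}\qquad(i\le j\le l).
\end{equation}

\begin{lem}\label{lem:independent}
For all large $k$, the fields $E_0$ and $E_k$ are independent.
\end{lem}

\begin{proof}
We may assume that $y$ is a window, so that it lies in $L$. For $0<k<l$, property \eqref{eq:markov} gives
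\[
\tdeg(y_0/E_k)=\tdeg(y_0/E_kE_l)\le\tdeg(y_0/E_l).
\]
Hence equality holds for $l>k\ge k_0$, for some $k_0$. The loci of $y_0$ over the fields $\ol{E_k}$, $k\ge k_0$, are then one and the same variety over $\Omega$. Its field of definition lies in $T=\bigcap_{k\ge k_0}\ol{E_k}$.

If $c\in T$, then $\sigma^{-j}c\in\ol{E_{k_0}}$ for all $j\ge0$. So $c$ is transformally algebraic over $K$. Moreover $T$ is stable under $\Aut(\Omega/L)$, so the minimal polynomial of $c$ over $L$ has coefficients in $T\cap L=K$. Thus $T=\ol K$, and the lemma follows.
\end{proof}

\subsection{The Finite Cover}
Let $\Pi_i=\Aut(\ol{E_i}/E_i)$. For $i<j$, let $R_{ij}\subseteq\Pi_i\times\Pi_j$ be the image of $\Aut(\ol{E_{ij}}/E_{ij})$ under restriction. By \eqref{eq:markov}, automorphisms of $\ol{E_{ij}}$ and $\ol{E_{jl}}$ which agree on $\ol{E_j}$ have a common extension. So $R_{il}$ is the composite of the relations $R_{ij}$ and $R_{jl}$.

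Call the state \emph{full} if $R_{0k}=\Pi_0\times\Pi_k$ for all large $k$. The next argument is borrowed from the theory of group shifts; compare \cite{Ki}.

\begin{lem}\label{lem:cover}
There is a finite extension $\widetilde L$ of $L\ol K$, Galois over $L$ and $\sigma$-invariant, such that every $L'$ as in Proposition \ref{prop:presentation} contains a full state.
\end{lem}

\begin{proof}
Start with a window $y$. For large $k$, the subgroup $R_{0k}$ is open in $\Pi_0\times\Pi_k$. This is because $E_{0k}$ is finitely generated over $E_0E_k$, and $\ol{E_0}$ and $\ol{E_k}$ are linearly disjoint by Lemma \ref{lem:independent}. The subgroups
\[
\{\tau\in\Pi_i:(\tau,1)\in R_{i,i+k}\},\qquad\{\tau\in\Pi_i:(1,\tau)\in R_{i-k,i}\}
\]
increase with $k$ and are eventually open. So they are constant for $k\ge k_1$, say equal to $N_i^+$ and $N_i^-$. Conjugation by $\sigma$ shifts all the indices, so $k_1$ is independent of $i$. By composing relations we see that, for $(\tau,\tau')\in R_{ij}$,
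\begin{equation}\label{eq:propagate}
\tau'\in N_j^+\Rightarrow\tau\in N_i^+,\qquad\tau\in N_i^-\Rightarrow\tau'\in N_j^- .
\end{equation}

Let $\widetilde E_i\subseteq\ol{E_i}$ be the fixed field of $H_i=N_i^+\cap N_i^-$. It is finite over the perfect hull of $E_i$, and $\sigma\widetilde E_i=\widetilde E_{i+1}$. Its definition uses only the fields $E_i$, so it is stable under $\Aut(\Omega/L)$. Hence $\widetilde L=L\widetilde E_0$ is Galois over $L$ and finite over $L\ol K$, and it does not depend on the extension of $\sigma$.

We check that $\widetilde L$ is $\sigma$-invariant. Let $\tau\in\Aut(\Omega/\widetilde L)$, with restrictions $\tau_i\in\Pi_i$. Then $\tau_0\in H_0$, so $\tau_i\in N_i^+$ for all $i\le0$ by \eqref{eq:propagate}. Given $j$, choose $i\le\min(0,j-k_1)$. The group $R_{ij}$ contains $(\tau_i,\tau_j)$ and $(\tau_i,1)$. So it contains $(1,\tau_j)$, and $\tau_j\in N_j^-$. Symmetrically, $\tau_j\in N_j^+$. Thus $\tau$ fixes every $\widetilde E_j$, and $\widetilde L$ is generated over $L$ by all of them.

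Now let $L'$ be given. The field $\widetilde E_0$ lies between $\ol K$ and $L'\ol K$, and it is stable under $\Gal(L'\ol K/L')=\Gal(\ol K/K)$. By Galois descent it is generated over $\ol K$ by its intersection with $L'$. So we can enlarge $y$ to a state $y'$ in $L'$ such that $\ol K(y')$ has perfect hull $\widetilde E_0$. The groups $\Pi_i$ attached to $y'$ are the $H_i$.

Let $k\ge2k_1$, and let $\tau_0\in H_0$ and $\tau_k\in H_k$. Composing through the identity of $\Pi_{k_1}$, we find $\tau\in\Aut(\ol{E_{0k}}/E_{0k})$ which restricts to $\tau_0$ and $\tau_k$. By \eqref{eq:propagate}, its restriction to $\ol{E_i}$ lies in $H_i$ for each $0\le i\le k$. So $\tau$ fixes $y'_0,\ldots,y'_k$. This shows that $y'$ is full.
\end{proof}

\begin{lem}\label{lem:prolong}
If $y$ is full, then so is $(y_0,\ldots,y_J)$ for every $J\ge0$.
\end{lem}

\begin{proof}
Let automorphisms of $\ol{E_{0J}}$ over $E_{0J}$ and of $\ol{E_{k,k+J}}$ over $E_{k,k+J}$ be given, with $k$ large. Their restrictions to $\ol{E_J}$ and $\ol{E_k}$ extend to an automorphism of $\ol{E_{Jk}}$ over $E_{Jk}$. Glue the three automorphisms using \eqref{eq:markov}.
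\end{proof}

\subsection{Irreducibility of the Fibers}
The next proof uses a standard specialization argument, familiar from the independence theorem for difference fields \cite{CH}.

\begin{lem}\label{lem:primary}
If $y$ is full, then for all large $k$ the field $E_0E_k$ is separably closed in $E_{0k}$.
\end{lem}

\begin{proof}
Choose $j$ with both $j$ and $k-j$ large. Put $P=\ol{E_{0j}}$ and $P'=\ol{E_{jk}}$. By \eqref{eq:markov} and Lemma \ref{lem:independent}, the fields $E_0,E_j,E_k$ are independent. We claim that
\begin{equation}\label{eq:intersection}
PP'\cap\ol{E_0E_k}=\ol{E_0}\,\ol{E_k}.
\end{equation}
We use the following principle. If a tuple is independent from some parameters over an algebraically closed field, then any constructible condition over these parameters which it satisfies has a solution in that field.

Let $c$ lie in the left hand side of \eqref{eq:intersection}. Write $c=\rho(\alpha,\beta)$, with $\rho$ a rational function and with tuples $\alpha$ in $P$ and $\beta$ in $P'$. The tuple $\beta$ is independent from $(\alpha,c)$ over $\ol{E_jE_k}$. So we may assume that $\beta$ lies in $\ol{E_jE_k}$. Symmetrically, we may assume that $\alpha$ lies in $\ol{E_0E_j}$.

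The coordinates of $\alpha$ and $\beta$ are now roots of nonzero polynomials over $\ol K[y_0,y_j]$ and $\ol K[y_j,y_k]$ respectively. Consider the statement that these polynomials are nonzero and have roots with $c=\rho(\alpha,\beta)$. It is a constructible condition on $y_j$ over $\ol{E_0E_k}$. Since $y_j$ is independent from this field, the condition has a solution in $\ol K$. This gives $c\in\ol{E_0}\,\ol{E_k}$, and proves the claim.

Let $\tau\in\Aut(\ol{E_0E_k}/E_0E_k)$. Since $y$ is full, there is an automorphism of $P$ over $E_{0j}$ which agrees with $\tau$ on $\ol{E_0}$ and is trivial on $\ol{E_j}$. There is a similar automorphism of $P'$ which agrees with $\tau$ on $\ol{E_k}$. By \eqref{eq:markov} they glue to an automorphism of $PP'$ over $E_{0k}$. By \eqref{eq:intersection}, the field $PP'$ is linearly disjoint over $\ol{E_0}\,\ol{E_k}$ from the Galois extension $\ol{E_0E_k}$. So $\tau$ extends to an automorphism fixing $E_{0k}$. As $\tau$ was arbitrary, the lemma follows.
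\end{proof}

\subsection{Proof of Proposition \ref{prop:presentation}}
Take $\widetilde L$ and a full state $y$ in $L'$ from Lemma \ref{lem:cover}. Let $V$ and $W$ be the loci of $y_0$ and $(y_0,y_1)$ over $K$. They are geometrically irreducible, since $L'$ is regular over $K$.

By \emph{shrinking} we mean replacing $y$ by $(y,1/h(y))$, where $h$ is a polynomial over $K$ with $h(y)\ne0$. This replaces $V$ by the open set $V_h$ and $W$ by $W\cap(V_h\times V_h^\sigma)$. It does not change the fields $E_i$. If conditions (1) and (2) of Definition \ref{def:mixing} hold, they continue to hold after shrinking.

\textbf{Step 1.} After shrinking, $(V,W)$ is mixing of dimension $d$.

Since $y$ is full, $R_{01}$ projects onto $\Pi_0$. So the generic fiber of $W\to V$ is geometrically irreducible, of dimension $d$. After shrinking, all nonempty fibers are irreducible of dimension $d$. The same is then true of the maps $W^{[k+1]}\to W^{[k]}$. By induction on $k$, the chains of length $k$ with a given source have dimension at most $kd$, and $W^{[k]}$ has at most one component of dimension $v+kd$. The locus $Z_k$ of $(y_0,\ldots,y_k)$ is such a component.

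Let $k$ be large. By Lemmas \ref{lem:independent} and \ref{lem:primary}, the map $Z_k\to V\times V^{\sigma^k}$ is dominant with geometrically irreducible generic fiber. So its fibers are irreducible of dimension $kd-v$ over some dense open set. Let $D$ be the union of the other components of $W^{[k]}$ and the part of $Z_k$ which does not lie over this open set. Then condition (2) holds, and $\dim D<v+kd$. After shrinking again, the fibers of $D\to V$ have dimension less than $kd$, which gives condition (1). Repeat the argument for $k+1$.

\textbf{Step 2.} Assertion (1).

The formula $\varphi$ follows from finitely many difference equations and one inequation satisfied by $\xi$. Before applying Step 1, replace $y$ by $(y_0,\ldots,y_J)$; this is permitted by Lemma \ref{lem:prolong}. For $J$ large, the given conditions are algebraic conditions on this tuple. Shrink so that the inequation holds on $V$, and so that $V$ has finite fibers over the coordinates of the window.

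The equations of $W$ force every point of $X_W(K')$ to consist of the successive transforms of a single tuple, followed by the inverses which were adjoined. Let $\pi$ be the projection to the coordinates occupied by $\xi$. Then the image of such a point under $\pi$ satisfies $\varphi$. It also determines the window, so the fibers of $\pi$ are bounded.

\textbf{Step 3.} Assertion (2).

Suppose that $L'=L$. Then each coordinate $c$ of the original state $y$ satisfies an identity
\[
f(\xi)\cdot\sigma^s(c)^{t}=f'(\xi),
\]
where $f,f'$ are difference polynomials with $f(\xi)\ne0$, and $t$ is a power of the characteristic exponent. Let $f_0$ be the product of the polynomials $f$ which occur. In Step 2, include among the given conditions these identities, the inequation $f_0\ne0$, and finitely many equations defining $X$. Then $\pi$ is injective on $X_W(K')$, with image contained in $X\cap\{f_0\ne0\}$.

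Let $S\subseteq L$ be the perfect inversive ring generated over $K$ by $\xi$ and $1/f_0(\xi)$. It contains the original state. Each $\xi^*\in X(K')$ with $f_0(\xi^*)\ne0$ defines a homomorphism $S\to K'$ of difference rings. Such a point lies in the image of $\pi$ exactly when this homomorphism kills none of the finitely many elements inverted in the course of shrinking. We may take these elements to lie in $S$, by clearing denominators. So the condition is the nonvanishing at $\xi^*$ of one difference polynomial, which does not vanish at $\xi$. This defines $U$. \qed

\section{Ultraproducts of Finite Difference Fields}\label{sec:ultra}

We now combine the results of the last two sections. Fix an aperiodic ultraproduct $F=\prod F_i/\mathcal U$. It is $\aleph_1$-saturated.

\begin{lem}\label{lem:los}
Let $(V,W)$ be a mixing correspondence of dimension $d$ over $F$, and let $\eta>0$. Then for almost all $i$,
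\[
\bigl||X_W(F_i)|-|F_i|^d\bigr|\le|F_i|^{d-1/2+\eta}.
\]
\end{lem}

\begin{proof}
Dimension and irreducibility are definable in families over algebraically closed fields, uniformly in the characteristic. Fix $k$ and a bound on the degrees of the equations of the sets $D$. Then Definition \ref{def:mixing} is a quantifier free condition on the coefficients of finitely many transforms of $V$ and $W$. So it holds over almost all $F_i$, and Proposition \ref{prop:mixing-count} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Apply Proposition \ref{prop:presentation} with $K=F$. Since $X$ is transformally regular, $\widetilde L=L\ol F$, so we may take $L'=L$. Letting $\varphi$ define a given nonempty open subset of $X$, we obtain a nonempty open set $U_0$ such that $U_0(F)$ is contained in $\varphi(F)$ and is in definable bijection with $X_W(F)$, for a mixing correspondence of dimension $d$. By {\L}o\'s's theorem and Lemma \ref{lem:los}, the required estimate holds for $U_0$.

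Fix one such $U_0$, and let $U\subseteq U_0$ be any nonempty open subset. Applying the same argument to $U$ gives a set $U_1$ with $U_1(F)\subseteq U(F)\subseteq U_0(F)$ for which the estimate also holds. It therefore holds for $U$. \qed

\subsection{Proof of Theorem \ref{thm:coarse}}
Let $d$ be the transformal transcendence degree of $\xi$ over $A$.

\textbf{The upper bound.} Choose $d$ coordinates of $\xi$ forming a transformal transcendence basis. Each remaining coordinate is a root of a nonzero difference polynomial, whose coefficients are difference polynomials over $A$ in the chosen coordinates. The formula expressing this belongs to the quantifier free type of $\xi$. By Corollary \ref{cor:zeros}, for every $\eta>0$ it has at most $|F_i|^{d+\eta}$ solutions in almost all $F_i$.

\textbf{The lower bound.} Let $\varphi$ be a quantifier free formula over $A$ satisfied by $\xi$. We must show that it has coarse dimension at least $d$. Shrinking $A$ can only increase the transformal transcendence degree of $\xi$, so we may assume that $A$ is countable.

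We first enlarge the base so that it contains generators for the finite extensions of $F$. At least a proportion $1/2j$ of the monic polynomials of degree $j$ over $F_i$ are irreducible. By Corollary \ref{cor:zeros}, the proportion whose coefficients satisfy a given nontrivial difference equation tends to zero. By saturation we can therefore choose, successively for each $j$, an irreducible monic polynomial of degree $j$ over $F$ whose coefficients are transformally independent over $A$, $\xi$ and the earlier choices. Let $K$ be the set of elements of $F$ which are transformally algebraic over $A$ and all these coefficients.

The tuple $\xi$ still has transformal transcendence degree $d$ over $K$. The field $F$ has exactly one extension of each degree, so $\ol F=F\ol K$. Put
\[
L=K(\xi)_\sigma,\qquad L'=\ol L\cap F .
\]
Then $K$ is transformally algebraically closed in $L'$. The fields $\ol L$ and $F$ are linearly disjoint over $L'$, and $F\ol L=F\ol K$. It follows that $\ol L=L'\ol K$.

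Proposition \ref{prop:presentation} therefore applies. It gives a mixing correspondence of dimension $d$ over $K$, and a definable map $X_W(F)\to\varphi(F)$ whose fibers have size at most some integer $m$. By Lemma \ref{lem:los},
\[
|\varphi(F_i)|\ge|F_i|^d/2m
\]
for almost all $i$, as required. \qed

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968), 239--271.

\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{A Gauss sum estimate in arbitrary finite fields}, C. R. Math. Acad. Sci. Paris 342 (2006), 643--646.

\bibitem{CFK} R. Canetti, J. Friedlander, S. Konyagin, M. Larsen, D. Lieman and I. Shparlinski, \emph{On the statistical properties of Diffie--Hellman distributions}, Israel J. Math. 120 (2000), 23--46.

\bibitem{CH} Z. Chatzidakis and E. Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999), 2997--3071.

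\bibitem{Co} R. M. Cohn, \emph{Difference Algebra}, Interscience, 1965.

\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem{Do} H. Dobbertin, \emph{Almost perfect nonlinear power functions on $GF(2^n)$: the Niho case}, Inform. and Comput. 151 (1999), 57--72.

\bibitem{DH} Y. Dor and E. Hrushovski, \emph{Specialization of difference equations and high Frobenius powers}, arXiv:2212.05366.

\bibitem{Fu} K. Fujiwara, \emph{Rigid geometry, Lefschetz--Verdier trace formula and Deligne's conjecture}, Invent. Math. 127 (1997), 489--533.

\bibitem{HHYZ} M. Hils, E. Hrushovski, J. Ye and T. Zou, \emph{Lang--Weil type estimates in finite difference fields}, arXiv:2406.00880.

\bibitem{Hr} E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

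\bibitem{Ka} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001), 29--44.

\bibitem{KL} T. Kaufman and S. Lovett, \emph{New extension of the Weil bound for character sums with applications to coding}, Proc. 52nd IEEE Symposium on Foundations of Computer Science (2011), 788--796.

\bibitem{Ki} B. Kitchens, \emph{Expansive dynamics on zero-dimensional groups}, Ergodic Theory Dynam. Systems 7 (1987), 249--261.

\bibitem{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954), 819--827.

\bibitem{Ry} M. Ryten, \emph{Model theory of finite difference fields and simple groups}, PhD thesis, University of Leeds, 2007.

\bibitem{SV} K. V. Shuddhodan and Y. Varshavsky, \emph{The Hrushovski--Lang--Weil estimates}, arXiv:2106.10682.

\bibitem{Va} Y. Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. 17 (2007), 271--319.

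\bibitem{Wan} D. Wan, \emph{Rationality of partial zeta functions}, Indag. Math. 14 (2003), 285--292.

\bibitem{WZ} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.

\bibitem{Zou} T. Zou, \emph{Pseudofinite difference fields and counting dimensions}, J. Math. Log. 21 (2021).

\end{thebibliography}

\end{document}
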